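\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\dd}{{\rm d}}
\newcommand{\e}[1]{\,{\rm e}^{#1}\,}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Lim}{Lim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\caR}{{\mathcal R}}
\newcommand{\caZ}{{\mathcal Z}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Ground states and Gibbs states of XY and Heisenberg models]{Periodic ground states and Gibbs states\\ of the quantum XY and Heisenberg models}
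\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all periodic ground states and Gibbs states of the quantum XY model, of the Heisenberg antiferromagnet, and of the easy-plane XXZ models. For every dimension, spin, and temperature, they are the mixtures of the rotations of a single state. It follows that the Heisenberg chain never dimerises, and that it is gapless for every half-odd-integer spin.
\end{abstract}

\maketitle

\section{Introduction \& results}
\label{sec intro}

A magnet is expected to have one pure phase for each direction of its order parameter, and no other. Among translation-invariant states, this is known for the Ising model \cite{Bod,Rao}, and for the classical XY model wherever its free energy is differentiable \cite{FP}. The proofs rely on correlation inequalities, of which few are available for quantum spins. Benassi, Lees, and Ueltschi obtained Ginibre inequalities for the quantum XY model and used them to construct part of a state with $+$ boundary conditions \cite{BLU}. They expected this state to be extremal, and its rotations to exhaust the translation-invariant extremal states. The same picture is conjectured for Heisenberg models in \cite{BFU}, and it underlies the work of Koma and Tasaki on symmetry breaking in ground states \cite{KT}.

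We prove that this picture is correct, with no restriction on the dimension, the spin, or the temperature. Zero temperature is included, and this has consequences for Haldane's conjecture.

Let $S \in \frac12\bbN$, and let $S_x^1, S_x^2, S_x^3$ be the components of a spin $S$ at the site $x \in \bbZ^d$. The hamiltonian in a finite domain $\Lambda$ is
\begin{equation}
\label{Ham}
H_\Lambda = -\sum_{\{x,y\}\subset\Lambda} J_{x-y} \bigl( S_x^1 S_y^1 + S_x^2 S_y^2 + \Delta S_x^3 S_y^3 \bigr) - b \sum_{x\in\Lambda} S_x^3 .
\end{equation}
The couplings $J_x = J_{-x} \geq 0$ have finite range, and $J_x>0$ when $|x|=1$. Write $(-1)^x = (-1)^{x_1+\dots+x_d}$. We consider three cases, each with an order parameter $\vec M_x$ that has $N$ components.
\begin{itemize}
\item[(XY)] $|\Delta|<1$ and $b \in \bbR$. Here $N=2$ and $\vec M_x = (S_x^1,S_x^2)$.
\item[(AF)] $\Delta=-1$, $b=0$, and $J_x = 0$ when $(-1)^x=1$. Here $N=3$ and $\vec M_x = (S_x^1,S_x^2,(-1)^x S_x^3)$.
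\item[(F)] $\Delta=1$ and $b=0$. Here $N=3$ and $\vec M_x = \vec S_x$.
\end{itemize}
The first case contains the XY model and hard-core bosons at any chemical potential. The second is the Heisenberg antiferromagnet: rotating the odd spins by $\pi$ about the third axis turns $H_\Lambda$ into $\sum J_{x-y} \vec S_x \cdot \vec S_y$ and $\vec M_x$ into $(-1)^x \vec S_x$. In all cases $SO(N)$ acts on the observables by on-site automorphisms that rotate $\vec M_x$, preserve $H_\Lambda$, and commute with the translations $\tau_x$, $x \in 2\bbZ^d$. We call them \emph{rotations}.

Fix $\beta \in (0,\infty]$. A state $\omega$ of the infinite system is an \emph{equilibrium state} if
\begin{equation}
\label{EEB}
\omega(A^*[H,A]) \geq \frac1\beta\, \omega(A^*A) \log \frac{\omega(A^*A)}{\omega(AA^*)}
\end{equation}
for all local operators $A$, the right side being $0$ when $\beta=\infty$. These are the KMS states when $\beta<\infty$ and the ground states when $\beta=\infty$ \cite[Section 5.3]{BR}. A state is \emph{periodic} if it is invariant under translations in $L\bbZ^d$ for some $L$, which we always take to be even.

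Let $\Lambda_n = \{-n,\dots,n\}^d$. Put $\beta_n = \beta$ if $\beta<\infty$, and $\beta_n = n$ otherwise. The spontaneous magnetisation is
\begin{equation}
\label{def m}
m^* = \lim_{h\downarrow0} \lim_{n\to\infty} \frac1{h\beta_n|\Lambda_n|} \log \frac{\Tr \e{-\beta_n (H_{\Lambda_n} - h\sum_x S_x^1)}}{\Tr \e{-\beta_n H_{\Lambda_n}}} .
\end{equation}

\begin{theorem}
\label{thm main}
In each of the three cases, the following holds for all $d\geq1$, all $S$, and all $\beta\in(0,\infty]$.
\begin{itemize}
\item[(a)] For every unit vector $\vec a \in \bbR^N$, there is exactly one periodic equilibrium state $\omega_{\vec a}$ such that $\omega_{\vec a}(\vec M_x) = m^* \vec a$ for all $x$. These states are rotations of one another. They are factor states, and they are pure when $\beta=\infty$.
\item[(b)] Every periodic equilibrium state is equal to $\int \omega_{\vec a} \, \varrho(\dd\vec a)$ for some probability measure $\varrho$ on the unit sphere.
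\end{itemize}
In particular, the periodic equilibrium state is unique if and only if $m^*=0$.
\end{theorem}

For $\beta<\infty$, the factor KMS states are the extremal ones. The theorem does not decide whether $m^*>0$. For the nearest-neighbour XY model and antiferromagnet, positivity is known at low temperatures when $d\geq3$ and in the ground state when $d\geq2$; see \cite{DLS,KLS1,KLS2,Tas}, and the preprint \cite{CWN} for the spin $\frac12$ antiferromagnet on $\bbZ^2$. Theorem \ref{thm main} then says that the N\'eel states are the only extremal periodic ground states of the antiferromagnet. For the ferromagnet on $\bbZ^3$ at low temperature, a related result is the preprint \cite{OAI}, where the magnetisation of the symmetric state is shown to have deterministic length $m^*$.

\begin{corollary}
\label{cor limit}
Under the same assumptions:
\begin{itemize}
\item[(a)] The Gibbs states on tori of even side (for $\beta=\infty$, the normalised projectors onto the ground states) converge to the uniform mixture $\bar\omega$ of the $\omega_{\vec a}$. Further, $\bar\omega(\vec M_0 \cdot \vec M_x) \to (m^*)^2$ as $|x|\to\infty$.
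\item[(b)] The free energy density is continuously differentiable in $\beta \in (0,\infty)$. In case {\rm (XY)}, it is continuously differentiable in $(\Delta,b)$, and so is the ground state energy density.
\end{itemize}
\end{corollary}

Our second theorem concerns the chain. Haldane predicted that it is gapless when $S$ is half an odd integer \cite{Hal}. The theorems of Affleck and Lieb \cite{AL} and of Aizenman and Nachtergaele \cite{AN} give this only up to an alternative, namely that the ground state may be degenerate, for instance dimerised. We exclude dimerisation for all spins, and this is enough to conclude.

\begin{theorem}
\label{thm chain}
For every $S$, the Heisenberg chain $\sum_x \vec S_x \cdot \vec S_{x+1}$ has exactly one periodic ground state $\omega$. It is pure, and it is invariant under translations and rotations. If $S \in \{\frac12,\frac32,\dots\}$, the spectrum of its GNS hamiltonian meets $(0,\eps)$ for every $\eps>0$, and
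\[
\sum_{x\geq1} x \, \bigl| \omega(S_0^3 S_x^3) \bigr| = \infty .
\]
\end{theorem}

For $S=\frac12$, results of this kind are available through the six-vertex and random-cluster models, see \cite{DLM,Rya}. Uniqueness of the translation-invariant ground state for $S=1$ is the subject of \cite{Tas2}. We make no claim about the gap for integer spins, nor about states that are not periodic.

Corollary \ref{cor limit} and Theorem \ref{thm chain} are derived in Section \ref{sec applications}. The proof of Theorem \ref{thm main} does not use Ginibre's inequalities. It is based on the Lee--Yang theorem of Asano and of Suzuki and Fisher \cite{Asa,SF}, which is usually applied at nonzero field \cite{Dun,FR}. We apply it to the first-order variation of the pressure at zero field, which is a maximum over equilibrium states, and we find that this maximum is analytic in the perturbation. Too few perturbations of the hamiltonian preserve the Lee--Yang property for this to suffice. Section \ref{sec tools} produces many more, by inserting operators at random imaginary times. We then show that only one periodic state has maximal magnetisation (Section \ref{sec top}), and that no phase has a smaller one (Section \ref{sec all}).

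\section{Infinite volume limits and the Heisenberg chain}
\label{sec applications}

In this section we take Theorem \ref{thm main} for granted.

\begin{proof}[Proof of Corollary \ref{cor limit}]
A limit point of the torus states is a periodic equilibrium state that is invariant under rotations, so it is $\bar\omega$. The limit of the two-point function follows from clustering in the factor states $\omega_{\vec a}$.

The directional derivatives in (b) are given by maxima, over periodic equilibrium states, of the density of a rotation-invariant observable (see Lemma \ref{lem var}). This density is the same in all these states, so the directional derivatives are linear. A convex or concave function with this property is continuously differentiable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm chain}]
Shastry proved that $m^*=0$ in the ground state of the chain, for every $S$ (\cite{Sha}, see also \cite[Section 4.1]{Tas}). Uniqueness and purity follow from Theorem \ref{thm main}, and uniqueness implies invariance. By Corollary \ref{cor limit}, $\omega$ is the limit of the ground states of even rings. These are unique singlets, and they satisfy the infrared bound \cite{DLS,KLS1}
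\[
\bigl\langle \hat S^3_{-k} (H-E_0)^{-1} \hat S^3_k \bigr\rangle \leq \frac{C}{1+\cos k}, \qquad k \neq \pi,
\]
where $\hat S_k^3$ is the unitary Fourier transform of $S_x^3$ and $E_0$ is the ground state energy.

Let $\Sigma_n = \sum_{x=1}^{2n} S_x^3$. Let $\mu_n$ be the spectral measure of the GNS hamiltonian in the vector obtained by applying $\Sigma_n$ to the ground state. It is the weak limit of the corresponding measures on rings, since the states and the dynamics converge. Hence
\[
\int \frac{\mu_n(\dd E)}{E} \leq C \int_{-\pi}^{\pi} \frac{\sin^2 nk}{\sin^2 k} \, \dd k \leq Cn, \qquad
\int E \, \mu_n(\dd E) = \tfrac12 \omega\bigl( [\Sigma_n,[H,\Sigma_n]] \bigr) \leq C.
\]
So $\mu_n$ has no atom at $0$, and its mass $\omega(\Sigma_n^2)$ is $O(\sqrt n)$ by the Cauchy--Schwarz inequality.

If the spectrum misses some interval $(0,\eps)$, then $\omega(\Sigma_n^2) \leq C/\eps$. If the sum in the theorem is finite, then $\omega(\Sigma_n^2) = 2n \sum_x \omega(S_0^3S_x^3) + O(1)$, and the linear term must vanish. Either way, $\omega(\Sigma_n^2)$ is bounded.

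We conclude with the argument of Aizenman, Goldstein, and Lebowitz \cite{AGL}. The variables $S_x^3$ form a stationary process, which is mixing because $\omega$ is a factor state. If its partial sums are bounded in $L^2$, then $S_0^3 = f - f\circ\tau_1$ for some real $f\in L^2$. Since $S_0^3 \in \bbZ+\frac12$, the function $\e{2\pi\ii f}$ changes sign under the shift. This contradicts mixing.
\end{proof}

We can also identify the limits constructed in \cite[Theorem 5]{BLU}, for $S=\frac12$, $\Delta=b=0$, and $\beta<\infty$. By the monotonicity of \cite[Corollary 2]{BLU}, $+$ boundary conditions increase the magnetisation. A limit point of the states with these boundary conditions is therefore an equilibrium state with $\omega(S_x^1) \geq m^*$ for all $x$. By Theorem \ref{thm main}, the averages of its translates converge to $\omega_{(1,0)}$. The limits of $\langle \prod_{x\in A} S_x^i \rangle_\Lambda^{(+)}$, $i=1,2$, are translation-invariant, so they are the correlation functions of the extremal state $\omega_{(1,0)}$.

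\section{Small perturbations of the hamiltonian}
\label{sec tools}

We use the following standard facts \cite[Sections 2.6, 5.3, and 6.2]{BR}. They hold for every bounded finite-range interaction.
\begin{itemize}
\item[(E1)] Equilibrium states form a compact convex set. Consider Gibbs states whose domains exhaust $\bbZ^d$, whose inverse temperatures tend to $\beta$, and whose interactions have bounded range and tend to that of $H$. Their limit points are equilibrium states.
\item[(E2)] The restriction of an equilibrium state to a box $\Lambda$ minimises the free energy of $H_\Lambda$ (the energy, if $\beta=\infty$) up to an error $O(|\partial\Lambda|)$.
\item[(E3)] The central decomposition of an equilibrium state is carried by equilibrium states that are factor states. A factor state clusters: $\omega(A \, \tau_x B) - \omega(A)\omega(\tau_x B) \to 0$ as $|x|\to\infty$.
\item[(E4)] A state that is dominated by a multiple of a ground state is a ground state.
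\end{itemize}

\subsection{The derivative of the pressure}

To avoid subsequences, we let $\Lim_n$ be the limit along a fixed free ultrafilter, and we set $\Av_x f_x = \Lim_n |\Lambda_n|^{-1} \sum_{x\in\Lambda_n} f_x$. The magnetisation of a state is $\vec m(\omega) = \Av_x \omega(\vec M_x)$.

A \emph{perturbation} is a formal sum $V = \sum_x V_x$ of uniformly bounded operators, with $V_x$ supported within a bounded distance of $x$. It need not be periodic. We write $V_\Lambda$ for the sum of the terms supported in $\Lambda$, and $M^1 = \sum_x M_x^1$. Let $\nu_n = \beta_n|\Lambda_n|$ and $Z_n(V) = \Tr \e{-\beta_n (H_{\Lambda_n} - V_{\Lambda_n})}$. For hermitian $V$, define
\begin{equation}
F_0(V) = \lim_{t\downarrow0} \, \Lim_n \frac1{t\nu_n} \log \frac{Z_n(tV)}{Z_n(0)}, \qquad
F_+(V) = \lim_{g\to\infty} \bigl[ F_0(gM^1+V) - gm^* \bigr].
\end{equation}
Notice that $F_0(M^1) = m^*$. Both functionals are directional derivatives of convex functions. They are therefore sublinear, and they are bounded in absolute value by $\sup_x \|V_x\|$.

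A \emph{periodic random state} is a random equilibrium state whose law is invariant under some $L\bbZ^d$. We also call it a \emph{$0$-state}. It is a \emph{$+$-state} if $m_1(\omega) = m^*$ almost surely. The symbol $\bullet$ stands for $0$ or $+$.

For such random states, the ergodic theorem shows that averages $\Av_x$ of periodic local quantities are almost surely true limits, and $\bbE \Av_x$ is the expected average over one period cell. Since the central decomposition is canonical, it refines a $\bullet$-state into a $\bullet$-state that is almost surely a factor state. (Formally, one decomposes the state $f \otimes A \mapsto \bbE [f(\omega) \omega(A)]$, where $f$ runs over continuous functions.)

\begin{lemma}
\label{lem var}
Let $V$ be a hermitian perturbation.
\begin{itemize}
\item[(a)] Every equilibrium state satisfies $\Av_x \omega(V_x) \leq F_0(V)$ and $|\vec m(\omega)| \leq m^*$. If $m_1(\omega)=m^*$, then $\Av_x \omega(V_x) \leq F_+(V)$.
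\item[(b)] Assume that $V_x \in \{A_x^1,\dots,A_x^k\}$, where the $A_x^j$ are hermitian and $\tau_y A_x^j = A_{x+y}^j$ for $y \in 2\bbZ^d$. Then there is a $\bullet$-state, almost surely a factor state, such that
\[
F_\bullet(V) \leq \bbE \Av_x \max_j \omega(A_x^j).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The first inequality of (a) follows from (E2) and the Gibbs variational principle. We get the other two by applying it to $M^1$ in rotated states, and to $gM^1+V$.

For (b), convexity gives
\[
\frac1{t\nu_n} \log \frac{Z_n(tV)}{Z_n(0)} \leq \frac{\langle V_{\Lambda_n} \rangle_{n,t}}{|\Lambda_n|},
\]
where $\langle\cdot\rangle_{n,t}$ is the perturbed Gibbs state. Choose a sequence with $t\to0$ and $n\to\infty$ along which the left side tends to $F_0(V)$. Translate $\langle\cdot\rangle_{n,t}$ by a uniformly random point of $\Lambda_n \cap 2\bbZ^d$, and take a limit point of the resulting laws. It is invariant under $2\bbZ^d$, it is carried by equilibrium states by (E1), and it satisfies the bound for $F_0$.

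Applying this to $gM^1+V$, we get
\[
F_+(V) \leq g \, (\bbE m_1 - m^*) + \bbE \Av_x \max_j \omega(A_x^j).
\]
Thus $0 \leq m^* - \bbE m_1 \leq C/g$, and a limit point as $g\to\infty$ is a $+$-state that satisfies the bound for $F_+$. Finally, central decomposition can only increase the right side of the bound.
\end{proof}

Take $V=M^1$ in this proof, and average over all translations in $\Lambda_n$. We obtain a translation-invariant equilibrium state $\omega^+$ with $\omega^+(S_0^1)=m^*$. It is a limit of averaged Gibbs states with small positive fields in direction 1. We fix this state from now on.

A local operator $A$ is \emph{$\bullet$-null} if $\omega(A)=0$ almost surely, for every $\bullet$-state. Null operators form a vector space that is stable under translations and adjoints. It is also stable under complex conjugation in the usual $S^3$ basis, because $H_\Lambda$ and $M^1$ are real in this basis.

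All these notions apply to $r$ non-interacting copies of the system. Then $M^1$ is summed over the copies, and $m^*$ is replaced by $rm^*$.

\begin{lemma}
\label{lem null}
\hfill
\begin{itemize}
\item[(a)] If the terms of $V'$ are translates of finitely many hermitian $\bullet$-null operators, then $F_\bullet(V+V') = F_\bullet(V)$ for all hermitian $V$.
\item[(b)] Let $A$ be local and hermitian, and let $L \geq 1$. If $F_\bullet(\sum_{x\in L\bbZ^d} \eps_x \tau_x A) \leq 0$ for all signs $\eps_x = \pm1$, then $A$ is $\bullet$-null.
\item[(c)] Let $A$ be a $\bullet$-null operator of one copy, and let $B$ be a local operator of the other copies. Then $A \otimes B$ is $\bullet$-null for the system of $r$ copies.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), Lemma \ref{lem var}(b) gives $F_\bullet(\pm V') \leq 0$, and we use sublinearity. For (b), we apply Lemma \ref{lem var}(a) to each realisation $\omega$ of a $\bullet$-state, with $\eps_x$ the sign of $\omega(\tau_x A)$. The average of $|\omega(\tau_x A)|$ over $L\bbZ^d$ vanishes, so $\bbE|\omega(A)|=0$.

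For (c), we may assume that $B$ is a projector and that $A$ acts on the first copy. Let $\Omega$ be an equilibrium state of $r$ copies. Its marginals are equilibrium states by \eqref{EEB}. We claim that $\Omega(\,\cdot \otimes P)/\Omega(P)$ is an equilibrium state of the first copy, whenever $P$ is a local projector of the other copies with $\Omega(P)>0$.

For $\beta=\infty$, this is (E4). For $\beta<\infty$, the modular group of $\Omega$ preserves the von Neumann algebra of the first copy. By Takesaki's theorem \cite{Tak}, there is a conditional expectation $E$ onto this algebra that preserves $\Omega$. Since $P$ commutes with the algebra, $E(P)$ is a positive element of its centre. So $\Omega(\,\cdot\otimes P) = \Omega(\,\cdot\, E(P))$ satisfies the KMS condition.

Now let $\Omega$ be a $\bullet$-state. Take a multiple $L$ of its period such that the projectors $\tau_x B$, $x\in L\bbZ^d$, have disjoint supports. Measure them all in the state $\Omega$, with outcomes $\xi_x \in \{0,1\}$. Let $\omega$ be the conditional state of the first copy, that is, the martingale limit of the states conditioned on finitely many outcomes. By the claim, $\omega$ is a periodic random state. Its mean is the first marginal of $\bbE\Omega$, so it is a $\bullet$-state. Then $\Omega(A\otimes B) = \bbE[\xi_0 \, \omega(A) \,|\, \Omega] = 0$ almost surely.
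\end{proof}

\subsection{The Lee--Yang theorem}

We realise each spin as the symmetric subspace of $2S$ spins $\frac12$, as is done in \cite[Section 4]{BLU} for $S=1$. These constituents have Pauli matrices $\vec\sigma_p$, and $\Pi$ is the projector onto the symmetric subspaces. An operator $A$ on the constituents defines the spin operator $\Pi A \Pi$. In particular, $\Pi \vec\sigma_p \Pi = \vec S_x/S$ if $p$ belongs to the site $x$.

Fix a unit vector $\vec w$ in the 1-2 plane, the \emph{axis}. An operator is \emph{admissible} if it has the form
\[
K = \sum_{p\neq q} j_{pq} \bigl( \sigma_p^1\sigma_q^1 + \sigma_p^2\sigma_q^2 + \Delta_{pq} \sigma_p^3\sigma_q^3 \bigr) + \sum_p \vec k_p \cdot \vec\sigma_p + {\rm const},
\]
with $j_{pq}\geq0$, $\Delta_{pq} \in [-1,1]$, and complex fields that satisfy $\vec w \cdot \Re \vec k_p \geq |\Im \vec k_p|$. Admissible operators form a convex cone, which contains $-H_\Lambda$. The next lemma is a version of the results of \cite{Asa,SF,Dun}.

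\begin{lemma}
\label{lem LY}
Let $K_1(\zeta),\dots,K_k(\zeta)$ be admissible and holomorphic on a connected open subset of $\bbC$. Then $\Tr \Pi \e{K_1} \Pi \e{K_2} \cdots \Pi \e{K_k}$ either has no zeros or vanishes identically.
\end{lemma}

\begin{proof}
By a rotation we may take $\vec w = (1,0,0)$. Use the basis $|0\rangle, |1\rangle$ in which $\sigma^1 = {\rm diag}(1,-1)$ and $\sigma^2$ exchanges the two vectors. Say that $A$ is Lee--Yang if the multi-affine polynomial $\sum_{\eta,\eta'} \langle\eta|A|\eta'\rangle z^\eta (z')^{\eta'}$ has no zeros when all variables lie in the open unit disc. Asano contractions and Hurwitz's theorem give two facts (see \cite[Lemma 1 and Corollary 1]{WBGL}):
\begin{itemize}
\item Tensor products, nonzero products, and nonzero limits of Lee--Yang operators are Lee--Yang.
\item If $A$ is Lee--Yang, then $\Tr A \e{s\sum_p \sigma_p^1} \neq 0$ for all $s>0$.
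\end{itemize}

We check that $\e{K}$ is Lee--Yang when $K$ is admissible. By the Trotter formula, it is enough to treat one field, or one pair with $\Delta_{pq} = \pm1$. If $\psi_s = \e{s\vec k\cdot\vec\sigma}\psi$, then
\[
\tfrac{\dd}{\dd s} (\psi_s, \sigma^1\psi_s) \geq 2 \bigl( \Re k_1 - |\Im \vec k| \bigr) \|\psi_s\|^2 \geq 0.
\]
So the inequality $|\langle0|\psi\rangle| > |\langle1|\psi\rangle|$ is preserved, which settles the case of a field. For $\Delta_{pq}=1$, the polynomial is a positive multiple of
\[
(1+z_1z_1')(1+z_2z_2') + c\,(1+z_1z_2')(1+z_2z_1'), \qquad c\geq0.
\]
It vanishes only if $\phi(z_1) + c\phi(z_2) = 0$, where $\phi(z) = (1+zz_1')/(1+zz_2')$. This is impossible, since $\phi$ maps the unit disc onto a convex set that avoids $0$. For $\Delta_{pq}=-1$, we get the same polynomial with $z_2$ and $z_2'$ exchanged.

Finally, $\Pi$ is a limit of exponentials of admissible operators. The trace in the lemma is thus a locally uniform limit of functions without zeros, and Hurwitz's theorem applies.
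\end{proof}

\subsection{Random insertions}

Let $U \subset \bbC$ be a connected open set that meets $\bbR$. A continuous function $f : U \to \bbR$ is \emph{regular} if there is a harmonic function $u \leq f$ on $U$ with $u=f$ on $U\cap\bbR$. Regular functions are real analytic on $U\cap\bbR$. By Harnack's inequality, their locally uniform limits are regular. For operators we write $\Re A = \frac12(A+A^*)$.

The following proposition is our main tool. The perturbation $W$ in it need not preserve the Lee--Yang property.

\begin{proposition}
\label{prop key}
Fix $\bullet \in \{0,+\}$ and an axis with $w_1\geq0$. Let $V(\zeta)$ and $W(\zeta)$ be perturbations. For small $\delta>0$, let $T_{x,i}(\zeta)$, with $x\in\bbZ^d$ and $1\leq i\leq I$, be operators supported within a fixed distance of $x$. Suppose that all these objects are holomorphic and locally bounded in $\zeta\in U$, uniformly in $x$, and hermitian for real $\zeta$. Assume the following.
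\begin{itemize}
\item[(i)] For small $t>0$, the operator $-H_\Lambda + tV_\Lambda(\zeta)$ is admissible for all $\Lambda$ and $\zeta$. Each $T_{x,i}$ has the form $\Pi\e{K(\zeta)}\Pi$, with $K$ admissible and holomorphic.
\item[(ii)] We have $T_{x,i} = 1 + X_{x,i} + Y_{x,i}$. For each $\delta$ and $\zeta$, the $X_{x,i}$ are translates of finitely many $\bullet$-null operators. Further, $\|Y_{x,i}\| \leq C\delta$ and $\delta^{-1}\sum_i Y_{x,i} \to W_x$ as $\delta\to0$, uniformly in $x$ and $\zeta$.
\end{itemize}
Then $f(\zeta) = F_\bullet\bigl( \Re [V(\zeta)+W(\zeta)] \bigr)$ is regular. The case $I=0$, $W=0$ is allowed.
\end{proposition}

\begin{proof}
We introduce a random partition function and compute its moments. These will show that some realisation is close to $f$ at many points simultaneously.

\emph{The random partition function.} Fix $\delta,t>0$, a box $\Lambda = \Lambda_n$, and $g\geq0$, with $g=0$ if $\bullet=0$. Let $K = -H_\Lambda + t\,(V(\zeta)+gM^1)_\Lambda$. To each $T_{x,i}$ supported in $\Lambda$ we attach an independent Poisson process on $[0,\beta_n]$, of rate $t/\delta$. Let $s_1<\dots<s_l$ be all the points of these processes, and let $T_1,\dots,T_l$ be the corresponding operators. Set
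\[
\caZ(\zeta) = \frac{\e{-tgm^*\nu_n}}{Z_n(0)} \Tr \e{s_1K} T_1 \e{(s_2-s_1)K} T_2 \cdots T_l \e{(\beta_n-s_l)K}.
\]
By Lemma \ref{lem LY}, the function $u = (t\nu_n)^{-1} \log|\caZ|$ is harmonic on $U$, unless $\caZ\equiv0$.

\emph{Moments.} Let $\zeta_1,\dots,\zeta_k \in U$. Take $2k$ copies of the system. Copy $j\leq k$ carries the operators at $\zeta_j$, and copy $k+j$ carries their complex conjugates in the $S^3$ basis. By the Dyson expansion, $\bbE \prod_j |\caZ(\zeta_j)|^2$ is, up to the above normalisation, the partition function of these copies with perturbation $t(gM^1+\mathbb V)$, where
\[
\mathbb V = \sum_{j=1}^{2k} V^{(j)} + \frac1\delta \sum_{x,i} \Bigl( \bigotimes_{j=1}^{2k} T_{x,i}^{(j)} - 1 \Bigr).
\]
We have $|\Tr \e{A}| \leq \Tr \e{\Re A}$ for all matrices. So replacing $\mathbb V$ by $\Re\mathbb V$ gives an upper bound, and it changes nothing if all $\zeta_j$ are real.

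Insert $T = 1+X+Y$ in $\mathbb V$ and expand. By Lemma \ref{lem null}(a) and (c), the terms that contain a factor $X$ do not affect $F_\bullet(\Re \mathbb V)$. The remaining terms with two or more factors $Y$ contribute $O(\delta)$. All other terms act on a single copy, and $F_\bullet$ is additive over the copies for such perturbations. It is also invariant under complex conjugation. Hence $F_\bullet(\Re\mathbb V) \to 2\sum_j f(\zeta_j)$ as $\delta\to0$, uniformly in the $\zeta_j$.

Fix $r\in\bbN$, $\eta>0$, and a compact set $D\subset U$. We choose $\delta$ small, then $g$ large (if $\bullet=+$), then $t$ small. For suitable arbitrarily large $n$, we get
\begin{equation}
\label{moments}
\frac1{t\nu_n} \log \bbE \prod_{j=1}^k |\caZ(\zeta_j)|^2 - 2\sum_{j=1}^k f(\zeta_j) \
\begin{cases} \leq \eta & \text{if all } \zeta_j \in D, \\ \geq -\eta & \text{if all } \zeta_j \in D\cap\bbR, \end{cases}
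\end{equation}
for all $k\leq r+1$. Uniformity in the $\zeta_j$ holds for the following reason. At fixed $\delta$, the logarithm of the partition function with $\Re\mathbb V$, divided by $t\nu_n$, is Lipschitz on $D^k$ uniformly in $g,t,n$.

\emph{Choice of a realisation.} Let $D'$ be a compact subset of the interior of $D$, and let $\zeta_1,\dots,\zeta_r \in D'$ be real. We use size-biasing, a familiar device for disordered systems. Let $G = \prod_{j\leq r}|\caZ(\zeta_j)|^2$, and give the Poisson configurations the new density $G/\bbE G$. Under the new law, $G \geq \frac14\bbE G$ with probability at least $\frac34$. By \eqref{moments}, the new expectation of $|\caZ(\zeta)|^2$ is at most $\e{2t\nu_n(f(\zeta)+\eta)}$ for $\zeta \in D$. By Markov's inequality, there is a configuration such that
\[
G \geq \tfrac14 \bbE G \qquad \text{and} \qquad \int_D |\caZ(\zeta)|^2 \e{-2t\nu_n(f(\zeta)+\eta)} \dd^2\zeta \leq 4\,{\rm area}(D).
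\]

For this configuration $u$ is harmonic. Since $|\caZ|^2$ is subharmonic and $f$ is continuous, the second bound gives $u \leq f+2\eta$ on $D'$ when $n$ is large. The first bound gives $\sum_j u(\zeta_j) \geq \sum_j f(\zeta_j) - \eta$. Therefore $u(\zeta_j) \geq f(\zeta_j) - 2r\eta$ for every $j$.

We now let $D'$ exhaust $U$, we let the points $\zeta_j$ become dense in $U\cap\bbR$, and we let $r\eta\to0$. By Harnack's inequality, a subsequence of the functions $u$ converges locally uniformly. Its limit shows that $f$ is regular.
\end{proof}

\section{The case of maximal magnetisation}
\label{sec top}

We prove that $\omega^+$ is the only $+$-state. We begin with observables at a single site, for which we need a quantitative bound later.

\begin{lemma}
\label{lem sqrt}
There is a constant $C$ such that every equilibrium state satisfies
\[
\Av_x \bigl| \omega(\vec S_x) - \omega^+(\vec S_0) \bigr| \leq C \sqrt{m^* - m_1(\omega)} .
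\]
\end{lemma}

\begin{proof}
Let $B = \sum_x \vec v_x \cdot \vec S_x$, with real vectors $|\vec v_x| \leq 1$. Proposition \ref{prop key} applies to $V(\zeta) = M^1+\zeta B$ on the disc $|\zeta|<\frac12$, with $\bullet=0$, $\vec w = (1,0,0)$, and $I=0$. The resulting harmonic function equals $m^*$ at $0$ and is at most $m^*+S$. Its second derivatives near $0$ are thus bounded, independently of the $\vec v_x$. By Lemma \ref{lem var}(a), we have for real $|\zeta|\leq\frac14$ that
\[
m_1(\omega) + \zeta \Av_x \omega(B_x) \leq f(\zeta) \leq m^* + \zeta f'(0) + C\zeta^2.
\]
The choice $\omega=\omega^+$ shows that $f'(0) = \Av_x \omega^+(B_x)$. For general $\omega$, we take $\vec v_x$ in the direction of $\omega(\vec S_x) - \omega^+(\vec S_0)$ and optimise over $\zeta$.
\end{proof}

\begin{proposition}
\label{prop top}
For every local $A$, the operator $A - \omega^+(A)$ is $+$-null. Thus every $+$-state is almost surely equal to $\omega^+$.
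\end{proposition}

\begin{proof}
The local algebra is spanned by the operators $\Psi = \Pi \rho_1 \cdots \rho_k \Pi$, where $\rho_j = \vec v_j \cdot \vec\sigma_{p_j}$, the $\vec v_j$ are real unit vectors, and the constituents $p_j$ are distinct. We show by induction on $k$ that $\Psi^0 = \Psi - \omega^+(\Psi)$ is $+$-null. The case $k=1$ follows from Lemma \ref{lem sqrt}.

Let $k\geq2$. Null operators with a given support form a closed subspace, so we may take the $\vec v_j$ in general position. Then there is an axis with $w_1>0$, $\vec w\cdot\vec v_2=0$, and $\vec w\cdot\vec v_1\neq0$. Changing signs, we may assume that $\vec w\cdot\vec v_j\geq0$ for all $j$. Define
\[
\hat T(\zeta,s) = \Pi\, (1+\zeta\rho_1)(1+s\rho_2) \prod_{j=3}^k (1+\tfrac12\rho_j) \,\Pi, \qquad T(\zeta,s) = \frac{\hat T(\zeta,s)}{\omega^+(\hat T(\zeta,s))}.
\]
Here $\zeta$ lies in a small disc $U$ around $\frac12$, and $s$ is real and small. The operator $1+c\rho_j$ is a multiple of $\exp({\rm artanh}(c) \rho_j)$. So $T(\zeta,s)$ has the form required in Proposition \ref{prop key}(i). This holds for \emph{both} signs of $s$, since $\vec v_2$ is orthogonal to the axis.

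We expand the product. By the induction hypothesis,
\[
T(\zeta,s) = 1 + (\text{a $+$-null operator}) + \bigl( s\phi(\zeta) + O(s^2) \bigr) \Psi^0, \qquad \phi(\zeta) = \frac{2^{2-k}\zeta}{\omega^+(\hat T(\zeta,0))}.
\]
The denominator of $\phi$ is affine in $\zeta$, and it is positive at $0$ and at $\frac12$. Hence $\phi'(\frac12)>0$.

Given signs $\eps_x$, let $B = \sum_x \eps_x \tau_x \Psi^0$. We apply Proposition \ref{prop key} with $\bullet=+$, $V=0$, $I=2$, and
\[
T_{x,1} = \tau_x T(\zeta,\eps_x\delta), \qquad T_{x,2} = \tau_x T(\tfrac12,-\eps_x\delta), \qquad W(\zeta) = \bigl( \phi(\zeta) - \phi(\tfrac12) \bigr) B.
\]
It shows that $\zeta \mapsto F_+(W(\zeta))$ is differentiable at $\frac12$ along the real line. Since $F_+$ is positively homogeneous, we get $F_+(B) = -F_+(-B)$. Both $F_+(B)$ and $F_+(-B)$ are nonnegative, by Lemma \ref{lem var}(a) with the state $\omega^+$. So they vanish, and Lemma \ref{lem null}(b) completes the induction.
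\end{proof}

\begin{lemma}
\label{lem pure}
The state $\omega^+$ is a factor state. It is pure if $\beta=\infty$.
\end{lemma}

\begin{proof}
The central decomposition of $\omega^+$ is a $+$-state, so it is trivial.

Let $\beta=\infty$. Put the von Neumann algebra of $\omega^+$ in standard form, with representation $\pi$ and modular conjugation $\mathcal J$. Let $\psi$ be the vector of $\omega^+$ in the natural cone \cite[Section 2.5]{BR}. With $\bar B$ the complex conjugate of $B$, the formula
\[
\Omega(A\otimes B) = \bigl( \psi, \pi(A) \, \mathcal J \pi(\bar B) \mathcal J \, \psi \bigr)
\]
defines a translation-invariant state of two copies. Its marginals are $\omega^+$ and its complex conjugate. So $\Omega$ has minimal energy density, which makes it a ground state \cite[Theorem 6.2.58]{BR}, and it is a $+$-state.

By Proposition \ref{prop top} and Lemma \ref{lem null}(c), $\Omega$ is a product state. The operators $\mathcal J\pi(\bar B)\mathcal J$ are weakly dense in the commutant of $\pi$. Hence $(\psi,\pi(A)B'\psi) = \omega^+(A)(\psi,B'\psi)$ for all $B'$ in the commutant. Every positive functional dominated by $\omega^+$ has the form of the left side, so it is a multiple of $\omega^+$.
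\end{proof}

If $m^*=0$, every periodic equilibrium state is a $+$-state, and Theorem \ref{thm main} is proved.

\section{The case $m^*>0$}
\label{sec all}

We now assume that $m^*>0$, and we must exclude phases with $|\vec m|<m^*$. The idea is to tilt the magnetisation to a special angle. At this angle, a certain two-point observable is positive on weakly magnetised phases, yet bounded by a multiple of $m^*-|\vec m|$. A large field then selects the fully magnetised phase, and analyticity forces every positive field to do the same. We first collect the properties of equilibrium states that this argument requires.

\subsection{Two consequences of positivity}

Matrix elements in this subsection are taken in the $S^3$ basis, where $S_x^\pm = S_x^1 \pm \ii S_x^2$ have nonnegative entries. The \emph{charge} of a basis vector is its total $S^3$. If $B$ is a box and $s>0$, the entries of $\e{-sH_B}$ are strictly positive between vectors of equal charge, and they are zero otherwise.

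\begin{lemma}
\label{lem real}
Let $A$ be a local operator that has real entries and conserves the charge. Then $\omega(A)$ is almost surely real, for every periodic random state.
\end{lemma}

\begin{proof}
Let $\Psi = \ii(A-A^*)$, and let $B$ be a box that contains its support. Take $L$ so large that the blocks $B+x$, $x\in L\bbZ^d$, are disjoint and do not interact directly. By Lemma \ref{lem null}(b), it is enough to show that $F_0(V)\leq0$ for $V = \sum_{x\in L\bbZ^d} \eps_x\tau_x\Psi$.

Let $\Lambda=\Lambda_n$ and $K=-H_\Lambda$. We keep only the blocks contained in $\Lambda$, which changes $V_\Lambda$ by a boundary term. Choose $s<1$ such that $k = \beta_n/2s$ is an integer for all $n$; there are arbitrarily small such $s$. The Golden--Thompson inequality, in the form of \cite{Ara}, gives
\[
Z_n(tV) \leq \Tr X^k, \qquad X = \e{sK} \e{2stV_\Lambda} \e{sK}.
\]
Let $D_x$ be the part of $K$ that couples $B+x$ to its complement, plus a constant that makes all its entries nonnegative. We expand both factors $\e{sK}$ in Dyson series in $\sum_x D_x$, and we bound the entries of each term. Below, $t\leq1$, and the constants $C$ do not depend on $s$.

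If $D_x$ does not occur in a term, then the term has the tensor factor $\tau_x(\e{-sH_B} \e{2st\eps_x\Psi} \e{-sH_B})$. Its entries vanish between different charges. For equal charges, their zeroth order in $t$ is strictly positive and their first order is imaginary. Their moduli are therefore at most $1+C_st^2$ times their values at $t=0$.

If $D_x$ does occur, we bound the entries of $\e{2st\eps_x\Psi}$ by those of $1 + Cst\,\Theta$, where $\Theta$ is the matrix on $B$ with all entries equal to 1. We expand the product of these bounds, and we let $\mathcal I$ be the set of blocks that receive $\Theta$. Since $D_x$ occurs for every $x\in\mathcal I$, the term can only increase if we replace these $D_x$ by $D_x/s$ and multiply by $s^{|\mathcal I|}$. Summing the series again, we find that the entries of $X$ are bounded in modulus by those of
\[
X' = (1+C_st^2)^{|\Lambda|} \sum_{\mathcal I} (Cs^2t)^{|\mathcal I|} \e{sK_{\mathcal I}} \Bigl( \prod_{x\in\mathcal I} \tau_x\Theta \Bigr) \e{sK_{\mathcal I}},
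\]
where $K_{\mathcal I} = K + (\frac1s-1) \sum_{x\in\mathcal I} D_x$.

Since $s\|K_{\mathcal I}-K\| \leq C|\mathcal I|$, the Schatten norms satisfy $\|\e{sK_{\mathcal I}}\|_{2k} \leq \e{C|\mathcal I|} Z_n(0)^{1/2k}$. H\"older's inequality then gives
\[
\Tr X^k \leq \Tr (X')^k \leq \|X'\|_k^k \leq \bigl[ (1+C_st^2)(1+Cs^2t) \bigr]^{k|\Lambda|} Z_n(0).
\]
As $k|\Lambda| = \nu_n/2s$, we obtain $F_0(V)\leq Cs$, and we let $s\to0$.
\end{proof}

Let $e$ be a unit lattice vector. We apply Lemma \ref{lem real} to $S_x^+S_y^-$ and to $S_x^+S_{x+e}^+S_y^-S_z^-$, and we average over $z$ and then over $y$. By clustering, a periodic random factor state almost surely satisfies, for all $x$,
\begin{equation}
\label{aligned}
\omega(S_x^+) \, (m_1-\ii m_2) \in \bbR, \qquad \omega(S_x^+S_{x+e}^+) \, (m_1-\ii m_2)^2 \in \bbR.
\end{equation}

\begin{lemma}
\label{lem q}
The number $q^+ = \omega^+(S_0^+S_e^+)$ is strictly positive.
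\end{lemma}

\begin{proof}
We have $\omega^+(S_0^+) = m^*$, because $|\vec m(\omega^+)|\leq m^*$. By its construction, $\omega^+$ is nonnegative on operators with nonnegative entries. Since it clusters, there is a site $y$ such that $\omega^+(A')>0$, where $A' = S_0^+S_y^+$. Let $A = S_0^+S_e^+$, and let $B$ be a box that contains $0,e,y$.

Consider a Gibbs state $\langle\cdot\rangle$ in a large domain $\Lambda \supset B$, with density matrix $\e{\beta_nK}/Z$, where $K = -H_\Lambda + tM_\Lambda^1$ and $0\leq t\leq1$. Let $D$ consist of the terms of $K$ that couple $B$ to its complement, of the field $t$ inside $B$, and of a constant that makes all entries nonnegative. Let $K' = K-D$, and for small $s$ put
\[
\langle \,\cdot\, \rangle' = Z^{-1} \Tr \e{sK'} (\,\cdot\,) \e{sK'} \e{(\beta_n-2s)K}.
\]
We claim that
\[
\langle A\rangle \geq \langle A\rangle' \geq c_s \langle A'\rangle' \geq c_s \bigl( \langle A'\rangle - Cs \bigr),
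\]
where $c_s>0$ and $C$ do not depend on $\Lambda,n,t$, and $C$ does not depend on $s$.

The first inequality holds because $\e{sK}\geq\e{sK'}\geq0$ entrywise. For the second, notice that $\e{-sH_B}A\e{-sH_B}$ has strictly positive entries wherever the charge increases by 2. So it dominates a multiple of $\e{-sH_B}A'\e{-sH_B}$. The third follows from H\"older's inequality and from the Duhamel bound $\|\e{sK'}-\e{sK}\|_{\beta_n/s} \leq Cs\,Z^{s/\beta_n}$.

The resulting inequality between $\langle A\rangle$ and $\langle A'\rangle$ passes to averages and limits, hence to $\omega^+$. We conclude by taking $s$ small.
\end{proof}

\subsection{The magnetisation is not modulated}

\begin{lemma}
\label{lem flat}
For all $x,y$, the operator $S_x^2-S_y^2$ is $0$-null.
\end{lemma}

\begin{proof}
It is enough to treat $G_x = S_x^2 - S_{x+e}^2$, for each unit lattice vector $e$. A periodic random factor state almost surely satisfies
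\begin{equation}
\label{linear bound}
\Av_x |\omega(G_x)| \leq C (m^*-m_1).
\end{equation}
This is clear if $m_1<\frac12m^*$. Otherwise, \eqref{aligned} gives $\omega(G_x) = \frac{m_2}{m_1} \omega(S_x^1-S_{x+e}^1)$. We then use Lemma \ref{lem sqrt} and the bound $m_2^2 \leq 2m^*(m^*-m_1)$.

Given signs $\eps_x$, let $f(h) = F_0(hM^1 + \sum_x \eps_xG_x)$. Lemma \ref{lem var}(a) with the state $\omega^+$ gives $f(h)\geq hm^*$. Lemma \ref{lem var}(b) and \eqref{linear bound} give $f(h)\leq hm^*$ for $h\geq C$.

Proposition \ref{prop key} applies on the sector $|\Im \zeta| < \Re \zeta$, with $\vec w = (1,0,0)$ and $I=0$. It shows that $f$ is real analytic on $(0,\infty)$. Hence $f(h)=hm^*$ for all $h>0$, and $f(0)=0$ by continuity. We conclude with Lemma \ref{lem null}(b).
\end{proof}

\subsection{All phases have maximal magnetisation}

Fix a unit lattice vector $e$. To a state we associate the symmetric $N\times N$ matrix
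\[
c_{ij}(\omega) = \tfrac12 \Av_x \omega\bigl( M_x^iM_{x+e}^j + M_x^jM_{x+e}^i \bigr).
\]
Let $\caR$ be the closure of the union of the supports of the laws of $(\vec m,c)$, taken over all periodic random factor states. It is compact and invariant under rotations.

By \eqref{aligned}, the number $(c_{11}-c_{22}+2\ii c_{12})(m_1-\ii m_2)^2$ is real on $\caR$. So $c_{12}=0$ whenever $m_2=0$ and $m_1\neq0$, and this holds in every frame. If $\vec m\neq0$, it follows that every nonzero vector orthogonal to $\vec m$ is an eigenvector of $c$. Hence $c_{ij} = c_0\delta_{ij} + q\,m_im_j/|\vec m|^2$, where $q$ is bounded and continuous on $\caR\cap\{\vec m\neq0\}$. The observable that we use is
\begin{equation}
\label{def Q}
Q = c_{22} - \frac1N \Tr c; \qquad \text{for } \vec m \neq 0, \quad Q = q \Bigl( \frac{m_2^2}{|\vec m|^2} - \frac1N \Bigr).
\end{equation}

We claim that $q=q^+$ at the points of $\caR$ with $|\vec m|=m^*$. By a rotation we may assume that $m_1=m^*$. A periodic random state remains periodic when we condition it on $(\vec m,c)$ lying near the given point. Take its mean, average it over translations in $2\bbZ^d$, and pass to a limit. This gives a periodic equilibrium state with the given values of $(\vec m,c)$. It is $\omega^+$ by Proposition \ref{prop top}, so $q = c_{11}-c_{22} = q^+$.

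For $0\leq\mu<m^*$, let $\caR_\mu = \caR\cap\{m_2=\mu\}$. This set contains the values of $(\vec m,c)$ in a rotation of $\omega^+$.

\begin{lemma}
\label{lem face}
For $\lambda=\pm1$, the function $h \mapsto \max_{\caR_\mu} (hm_1+\lambda Q)$ is real analytic on $(0,\infty)$.
\end{lemma}

\begin{proof}
Let $\gamma_1=1$ and $\gamma_2=\lambda$, and choose real $\gamma_3,\gamma_4$ such that $\sum_j\gamma_j=0$. The number $\Gamma = \lambda + \frac12\sum_j\gamma_j^2$ can be made arbitrarily large. The sum of $\gamma_j\gamma_k$ over the five pairs other than $\{1,2\}$ is equal to $-\Gamma$.

We apply Proposition \ref{prop key} on the sector $|\Im\zeta|<\Re\zeta$, with $\bullet=0$, $\vec w=(1,0,0)$, and
\[
V_x(\zeta) = \zeta S_x^1 + 2\Gamma\mu S_x^2 - \Gamma\mu^2 - \frac\lambda N \vec M_x\cdot\vec M_{x+e}.
\]
The operator $-H_\Lambda+tV_\Lambda$ is admissible for small $t$. For $N=2$ this is because $J_e>0$ and $|\Delta|<1$. For $N=3$ the last term merely changes the value of $J_e$.

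Fix a large $\ell$. Let $i$ run over the $I$ quadruples of distinct sites $(y_1,\dots,y_4)$ with $y_1,y_3,y_4\in\Lambda_\ell$ and $y_2=y_1+e$. Set
\[
T_{x,i} = \prod_{j=1}^4 \Bigl( 1 + \sqrt{\delta/I} \; \gamma_j \, S^2_{x+y_j} \Bigr).
\]
This operator arises from real fields, orthogonal to the axis, on one constituent of each of the four sites. So assumption (i) holds. The term of order $\sqrt\delta$ is $0$-null by Lemma \ref{lem flat}. So assumption (ii) holds, with
\[
W_x = \frac{\lambda}{|\Lambda_\ell|} \sum_{y\in\Lambda_\ell} S^2_{x+y}S^2_{x+y+e} - \Gamma (\bar S_x)^2 + O(\Gamma/\ell), \qquad \bar S_x = \frac1{|\Lambda_\ell|} \sum_{y\in\Lambda_\ell} S^2_{x+y}.
\]
Thus $F_0(V(h)+W)$, with $h=\Re\zeta$, is a regular function of $\zeta$.

We claim that
\begin{equation}
\label{penalised}
\lim_{\ell\to\infty} F_0(V(h)+W) = \max_{\caR} \bigl[ hm_1 + \lambda Q - \Gamma(m_2-\mu)^2 \bigr].
\end{equation}
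The upper bound follows from Lemma \ref{lem var}(b) and from $\Av_x\omega((\bar S_x)^2) \geq m_2^2$. For the lower bound, take a periodic random factor state conditioned on $(\vec m,c)$ lying near a maximiser. By Lemma \ref{lem flat}, $\omega(S_x^2)=m_2$ almost surely. Clustering and dominated convergence then give $\bbE\Av_x\omega(S_x^2S_{x+y}^2) \to \bbE m_2^2$ as $|y|\to\infty$. Hence $\bbE\Av_x\omega((\bar S_x)^2) \to \bbE m_2^2$ as $\ell\to\infty$, and Lemma \ref{lem var}(a) gives the lower bound.

As $\Gamma\to\infty$, the right side of \eqref{penalised} decreases to the function of the lemma. All these functions are $S$-Lipschitz in $h$, so both limits are locally uniform, and they preserve regularity.
\end{proof}

\begin{proposition}
\label{prop all}
Every point of $\caR$ satisfies $|\vec m|=m^*$.
\end{proposition}

\begin{proof}
Let $Q_\mu = q^+ \bigl( (\mu/m^*)^2 - \frac1N \bigr)$. This is the value of $Q$ at the points of $\caR_\mu$ with $|\vec m|=m^*$. We first show that, for any constant $C$,
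\begin{equation}
\label{corner}
|Q-Q_\mu| \leq C(m^*-|\vec m|) \ \text{ on } \caR_\mu \qquad \Longrightarrow \qquad Q=Q_\mu \ \text{ on } \caR_\mu.
\end{equation}
Let $\bar m = \sqrt{(m^*)^2-\mu^2}$. On $\caR_\mu$ we have
\[
m_1 \leq \sqrt{|\vec m|^2-\mu^2} \leq \bar m - (m^*-|\vec m|),
\]
and the value $m_1 = \bar m$ is attained. Under the hypothesis of \eqref{corner}, the function of Lemma \ref{lem face} is therefore equal to $h\bar m + \lambda Q_\mu$ for $h\geq C$. By analyticity, this holds for all $h>0$. Letting $h\to0$, we get $\lambda Q \leq \lambda Q_\mu$ on $\caR_\mu$ for both signs of $\lambda$. This proves \eqref{corner}.

Take $\mu = m^*/\sqrt N$. Then $Q_\mu=0$, and by \eqref{def Q} we have on $\caR_\mu$ that
\[
Q = \frac qN \Bigl( \frac{(m^*)^2}{|\vec m|^2} - 1 \Bigr).
\]
The hypothesis of \eqref{corner} holds, so $Q=0$ on $\caR_\mu$. Any point of $\caR$ with $\mu\leq|\vec m|<m^*$ can be rotated into $\caR_\mu$, so it has $q=0$. But by compactness, $q$ is close to $q^+>0$ when $|\vec m|$ is close to $m^*$. Hence there is $\eta>0$ such that no point of $\caR$ satisfies $m^*-\eta<|\vec m|<m^*$.

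Because of this gap, the hypothesis of \eqref{corner} now holds for every $\mu\in[0,m^*)$. Suppose that some point of $\caR$ has $0<|\vec m|<m^*$. Rotating it into $\caR_0$, we find $q=q^+$. Rotating it into $\caR_{|\vec m|}$, we then find $q^+ = q^+ (|\vec m|/m^*)^2$, a contradiction. Suppose finally that some point has $\vec m=0$. All its rotations lie in $\caR_0$, so they all have $Q=-q^+/N$. But the average of $Q$ over rotations is zero, again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}

By Proposition \ref{prop top}, $\omega^+$ is the only periodic equilibrium state with $m_1=m^*$. In particular, it is invariant under the rotations that fix the first axis. Together with $|\vec m|\leq m^*$, this shows that $\omega^+(\vec M_x)$ points in direction 1 for all $x$. We define $\omega_{\vec a}$ to be the rotation of $\omega^+$ whose magnetisation is $m^*\vec a$. Part (a) follows from this uniqueness and from Lemma \ref{lem pure}.

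The central decomposition of a periodic equilibrium state is a periodic random factor state $\omega$. By Proposition \ref{prop all}, $\vec m(\omega) = m^*\vec a$ for a random unit vector $\vec a$. Apply to $\omega$ a rotation that brings $\vec a$ to the first axis, chosen as a measurable function of $\vec a$. Since $\vec a$ is invariant under translations in $2\bbZ^d$, the result is a $+$-state. It is equal to $\omega^+$ by Proposition \ref{prop top}. Hence $\omega=\omega_{\vec a}$ almost surely, which proves part (b). \qed

{\small
\begin{thebibliography}{99}

\bibitem{AL} I. Affleck, E.H. Lieb, \emph{A proof of part of Haldane's conjecture on spin chains}, Lett. Math. Phys. 12, 57--69 (1986)

\bibitem{AGL} M. Aizenman, S. Goldstein, J.L. Lebowitz, \emph{Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems}, J. Stat. Phys. 103, 601--618 (2001)

\bibitem{AN} M. Aizenman, B. Nachtergaele, \emph{Geometric aspects of quantum spin states}, Commun. Math. Phys. 164, 17--63 (1994)

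\bibitem{Ara} H. Araki, \emph{On an inequality of Lieb and Thirring}, Lett. Math. Phys. 19, 167--170 (1990)

\bibitem{Asa} T. Asano, \emph{Theorems on the partition functions of the Heisenberg ferromagnets}, J. Phys. Soc. Japan 29, 350--359 (1970)

\bibitem{BLU} C. Benassi, B. Lees, D. Ueltschi, \emph{Correlation inequalities for the quantum XY model}, J. Stat. Phys. 164, 1157--1166 (2016); arXiv:1510.03215

\bibitem{BFU} J.E. Bj\"ornberg, J. Fr\"ohlich, D. Ueltschi, \emph{Quantum spins and random loops on the complete graph}, Commun. Math. Phys. 375, 1629--1663 (2020)

\bibitem{Bod} T. Bodineau, \emph{Translation invariant Gibbs states for the Ising model}, Probab. Theory Related Fields 135, 153--168 (2006)

\bibitem{BR} O. Bratteli, D.W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 1 and 2}, second edition, Springer (1987, 1997)

\bibitem{CWN} N. Chadha, T. Wang, P.A. Nosov, M.G. Scheer, E. Khalaf, \emph{Establishing N\'eel order in the square-lattice antiferromagnetic Heisenberg model: a bootstrap proof}, arXiv:2611.03241

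\bibitem{DLM} H. Duminil-Copin, J.-H. Li, I. Manolescu, \emph{Universality for the random-cluster model on isoradial graphs}, Electron. J. Probab. 23, no. 96 (2018)

\bibitem{Dun} F. Dunlop, \emph{Analyticity of the pressure for Heisenberg and plane rotator models}, Commun. Math. Phys. 69, 81--88 (1979)

\bibitem{DLS} F.J. Dyson, E.H. Lieb, B. Simon, \emph{Phase transitions in quantum spin systems with isotropic and nonisotropic interactions}, J. Stat. Phys. 18, 335--383 (1978)

\bibitem{FP} J. Fr\"ohlich, C.-\'E. Pfister, \emph{Spin waves, vortices, and the structure of equilibrium states in the classical XY model}, Commun. Math. Phys. 89, 303--327 (1983)

\bibitem{FR} J. Fr\"ohlich, P.-F. Rodriguez, \emph{Some applications of the Lee--Yang theorem}, J. Math. Phys. 53, 095218 (2012)

\bibitem{Hal} F.D.M. Haldane, \emph{Continuum dynamics of the 1-D Heisenberg antiferromagnet: identification with the O(3) nonlinear sigma model}, Phys. Lett. A 93, 464--468 (1983)

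\bibitem{KLS1} T. Kennedy, E.H. Lieb, B.S. Shastry, \emph{Existence of N\'eel order in some spin-$\frac12$ Heisenberg antiferromagnets}, J. Stat. Phys. 53, 1019--1030 (1988)

\bibitem{KLS2} T. Kennedy, E.H. Lieb, B.S. Shastry, \emph{The XY model has long-range order for all spins and all dimensions greater than one}, Phys. Rev. Lett. 61, 2582--2584 (1988)

\bibitem{KT} T. Koma, H. Tasaki, \emph{Symmetry breaking and finite-size effects in quantum many-body systems}, J. Stat. Phys. 76, 745--803 (1994)

\bibitem{OAI} OpenAI, \emph{The spherical magnetization law for the three-dimensional quantum Heisenberg ferromagnet}, preprint, github.com/openai/math (2026)

\bibitem{Rao} A. Raoufi, \emph{Translation-invariant Gibbs states of the Ising model: general setting}, Ann. Probab. 48, 760--777 (2020)

\bibitem{Rya} K. Ryan, \emph{The spin-1/2 Heisenberg XXZ chain and the Lorentz mirror model with loop weight 2}, arXiv:2608.21306

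\bibitem{Sha} B.S. Shastry, \emph{Bounds for correlation functions of the Heisenberg antiferromagnet}, J. Phys. A 25, L249--L253 (1992)

\bibitem{SF} M. Suzuki, M.E. Fisher, \emph{Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models}, J. Math. Phys. 12, 235--246 (1971)

\bibitem{Tak} M. Takesaki, \emph{Conditional expectations in von Neumann algebras}, J. Funct. Anal. 9, 306--321 (1972)

\bibitem{Tas} H. Tasaki, \emph{Physics and Mathematics of Quantum Many-Body Systems}, Springer (2020)

\bibitem{Tas2} H. Tasaki, \emph{On the uniqueness of translation-invariant ground states of the $S=1$ Heisenberg and $J$--$D$ antiferromagnetic chains}, arXiv:2610.34330

\bibitem{WBGL} B. Wong, S. Bravyi, D. Gosset, Y. Liu, \emph{Lee--Yang tensors and Hamiltonian complexity}, arXiv:2602.03605

\end{thebibliography}
}

\end{document}
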